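\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\natural$}
\renewcommand{\refname}{Bibliography}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sC}{\mathscr C}
\newcommand{\sX}{\mathscr X}
\newcommand{\sH}{\mathscr H}
\newcommand{\sO}{\mathscr O}
\newcommand{\sR}{\mathscr R}
\newcommand{\sG}{\mathscr G}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Hom}{\operatorname{Hom}}
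\newcommand{\End}{\operatorname{End}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bp}{\mathbf p}
\newcommand{\bd}{\mathbf d}
\title{Convergence of Quantum Correlations\\ and a Kuranishi Theorem for Noncommutative Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the deformation theory of every smooth and proper dg algebra over $\C$, graded by $\Z$ or by $\Z/2$, is analytic. Such an algebra has a convergent minimal $A_\infty$-model, and a convergent semi-universal deformation over a germ of complex space from which every convergent deformation is induced. In the anomaly-free case the Gauss--Manin connection is of Gevrey class one in $\hbar$, and its normal form is holomorphic. It follows that the universal algebra of quantum correlations of any smooth and proper $\Z$-graded Calabi--Yau category, and with it the associated solution of the WDVV equation, is given by convergent power series. The main tool is a parametrix for the Hochschild complex, built from homological smoothness, which takes the place of the Green operator.
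\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

The correlation functions of an anomaly-free Batalin--Vilkovisky theory are governed by one algebraic structure. In the formulation of Park \cite{Park} it is a graded vector space $H$ with a unit and symmetric products $\grave m_2,\grave m_3,\dots$, called the \emph{on-shell quantum correlation algebra}. For finite dimensional $H$ the products are the Taylor coefficients, in distinguished \emph{quantum coordinates} $\tau$, of series $A_{ab}{}^c(\tau)$ which satisfy the associativity equations of WDVV type. These series are formal, and \cite{Park} sets questions of convergence aside. The recent treatments \cite{Wen,PY} are formal as well.

The two examples in \cite{Park} each come with an analytic theory of their own. For an isolated singularity one starts from a holomorphic unfolding \cite{KSaito,MSaito}. For a compact Calabi--Yau manifold \cite{BK} one has the Green operator of $\bar\partial$, as in Kuranishi's theorem \cite{Kur}.

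The general topological B-model has neither. Its input is a smooth and proper Calabi--Yau dg category, or equivalently the dg algebra $A$ of endomorphisms of a generator. Its deformations are governed by the Hochschild cochains of $A$. The negative cyclic complex plays the part of the quantum complex, with $\hbar$ as the cyclic parameter, and absence of anomaly is the degeneration of the Hodge-to-de~Rham spectral sequence. From these data one obtains a formal moduli space and a formal solution of the WDVV equation \cite{Bar,KKP,GPS}. We ask whether this moduli space is a complex space, and whether the correlations are Taylor coefficients of functions on it.

Algebraization does not answer this, because the moduli stack of smooth and proper dg categories is not algebraic \cite{AT}. Already a projective K3 surface has deformations along which no generator survives. In terms of $A$ these are deformations with curvature, and they have to be included; see \cite{BKP} for their relation with deformations of the category.

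Some pieces of an analytic theory exist. Kontsevich and Soibelman \cite{KS} observed that a smooth and proper $A_\infty$-algebra is determined by finitely many of its operations. Ext-algebras of coherent sheaves have convergent minimal models, by Dolbeault theory \cite{Toda}. Convergent potentials and $A_\infty$-algebras are studied in \cite{HK,vG}. We know of no earlier result which derives convergence of the moduli space from smoothness and properness alone. For the parallel problem in Gromov--Witten theory see \cite{CI,McL}.

\subsection{The Results}

Let $A$ be a dg algebra over $\C$, graded by $\Z$ or by $\Z/2$. We assume throughout that $A$ is \emph{proper}, so that $H^\bullet(A)$ is finite dimensional, and \emph{smooth}, so that $A$ is perfect as a bimodule over itself. Put $V=H^\bullet(A)[1]$ and let
\[
\g=\prod_{k\ge0}\Hom(V^{\otimes k},V)
\]
be the Lie algebra of Hochschild cochains. A minimal model of $A$ is an odd element $m=(m_2,m_3,\dots)$ of $\g$ with $[m,m]=0$. A \emph{deformation} over a local base is an element $\chi$ which vanishes at the base point and satisfies $[m+\chi,m+\chi]=0$. A component of arity $0$ is allowed. We call a cochain \emph{convergent} if its component of arity $k$ is holomorphic in the parameters, on a neighborhood independent of $k$, and is bounded there by $c^{k+1}$.

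Let $H=H^\bullet(\g)$ be the shifted Hochschild cohomology. Let $t^a$ be coordinates dual to a basis $e_a$ of $H$, graded so that $t^ae_a$ has degree one.

\begin{theorem}\label{thmA}
The algebra $A$ has a convergent minimal model $m$, and any two are related by a convergent isomorphism. The classes $e_a$ have convergent representatives. There are a convergent vector field $Q=O(t^2)$ and a convergent cochain $\varphi=t^ae_a+O(t^2)$ such that
\[
Q^2=0,\qquad Q\varphi+[m,\varphi]+\tfrac12[\varphi,\varphi]=0 .
\]
\end{theorem}

Thus the minimal $L_\infty$-model of the Hochschild complex converges, and so does its quasi-isomorphism to $\g$. Set the coordinates of nonzero degree equal to zero, and let $K$ be the germ of complex space cut out by the components of $Q$. It lies in $\HH^2(A)$, or in $\HH^{\mathrm{even}}(A)$ in the $\Z/2$-graded case. The restriction of $\varphi$ to $K$ is a deformation of $m$. The next statement is Kuranishi's theorem for noncommutative spaces.

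\begin{theorem}\label{thmB}
Let $\chi$ be a convergent deformation of $m$ over a germ $S$ of complex space, possibly singular or nonreduced. Then there are a holomorphic map $f:S\to K$ and a convergent equivalence between $\chi$ and $f^*\varphi$. The differential of $f$ is the Kodaira--Spencer map of $\chi$. The same holds with ``formal'' in place of ``convergent'' and ``holomorphic''.
\end{theorem}

We turn to the quantum theory. Following \cite{Park}, we call $A$ \emph{anomaly-free} if its negative cyclic homology is free over $\C[[\hbar]]$. Every $\Z$-graded $A$ is anomaly-free, by Kaledin's theorem \cite{Kal}. A \emph{splitting} is a lift of a basis of $\HH_\bullet(A)$ to negative cyclic homology.

Over a smooth formal base the negative cyclic homology of a deformation is then a free module with Getzler's connection $\nabla$. A splitting extends uniquely to a frame in which
\begin{equation}\label{normal}
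\nabla_a=\partial_a+\hbar^{-1}C_a(t),\qquad C_a\text{ independent of }\hbar .
\end{equation}
We single out the \emph{Gevrey} splittings, whose coefficients in $\hbar$ grow at most like $c^nn!$ (Definition~\ref{gevdef}). They always exist. In the $\Z$-graded case every homogeneous splitting is Gevrey.

\begin{theorem}\label{thmC}
Let $A$ be anomaly-free. For every convergent deformation over a smooth graded base and every Gevrey splitting, the matrices $C_a(t)$ in \eqref{normal} are holomorphic.
\end{theorem}

We call $A$ \emph{Calabi--Yau} if there is a class $\Omega\in\HH_\bullet(A)$ for which the cap product $\HH^\bullet(A)\to\HH_\bullet(A)$ is an isomorphism. This is implied by the usual Calabi--Yau condition. If $A$ is also anomaly-free then $Q=0$, so that \eqref{normal} applies to the universal deformation. The quantum coordinates $\tau$ and the structure constants are defined by
\begin{equation}\label{qcoord}
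d\tau^a\,(e_a\cap\Omega)=dt^a\,C_a\Omega,\qquad
C_{\partial/\partial\tau^a}(e_b\cap\Omega)=A_{ab}{}^c(\tau)\,(e_c\cap\Omega).
\end{equation}

\begin{theorem}\label{thmD}
Let $A$ be Calabi--Yau and anomaly-free, and fix a Gevrey splitting. Then the quantum coordinates are holomorphic coordinates, and the series $A_{ab}{}^c(\tau)$ converge. Their Taylor coefficients form an on-shell quantum correlation algebra with
\[
\|\grave m_n\|\le c^{\,n}\,n!\qquad(n\ge2).
\]
In particular this holds for every smooth and proper $\Z$-graded Calabi--Yau category and every homogeneous splitting.
\end{theorem}

Whenever the formal structure is a Frobenius manifold, its potential therefore converges. We also obtain holomorphic period maps for Calabi--Yau categories, and convergent quantizations of all projective Poisson manifolds.

The scope of these statements is as follows. The fibers of our families are convergent curved $A_\infty$-algebras, and we do not claim that they define smooth dg categories. In the $\Z/2$-graded case absence of anomaly is a hypothesis, and we say nothing about splittings which are not Gevrey.

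The difficulty in the proof is a loss of derivatives. One operation can be inserted into another of arity $k$ in $k$ ways, so the usual recursion for the Maurer--Cartan equation gives only factorial bounds. We show that smoothness yields a homotopy $h$ on the Hochschild complex which acts only at the two ends of a word. It commutes with all but boundedly many insertions. Hence $[D,h]$ is a bounded Fredholm operator which depends continuously on the $A_\infty$-structure, although the differential $D$ is unbounded. This is enough to run Newton's method. The scheme of iteration is the classical one of Kolmogorov and Moser, in the form for nonlinear complexes due to Hamilton \cite{Ham}. The passage from Gevrey estimates to a holomorphic normal form is modeled on the microlocal theory of singularities \cite{Mal,MSaito}.

\subsection{Organization}

In Sect.~\ref{s2} we construct the homotopy and prove the commutator estimate. Sect.~\ref{s3} contains two versions of Newton's method, one for existence and one for equivalence. In Sect.~\ref{s4} we prove Theorems~\ref{thmA} and~\ref{thmB}. In Sect.~\ref{s5} we study the Gauss--Manin connection and prove Theorem~\ref{thmC}. In Sect.~\ref{s6} we specialize to the Calabi--Yau case, prove Theorem~\ref{thmD} and give the applications.

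\section{A parametrix for the Hochschild complex}\label{s2}

In this section we translate smoothness into an operator on words. We fix a minimal model $m$, not yet assumed to converge.

\subsection{Notation}

Formulas are read with the Koszul sign rule, and all choices are homogeneous. The letter $c$ denotes constants which may change from line to line.

Let $x_1,\dots,x_p$ be a basis of $V^*$. Let $R=\C\langle\!\langle x_1,\dots,x_p\rangle\!\rangle$, with augmentation ideal $I$. Then $\g$ is the Lie algebra of continuous derivations of $R$, and $m$ is an odd derivation with $m^2=0$ and $m(x_i)\in I^2$. An \emph{equivalence} of deformations is an automorphism of $R$ over the base which intertwines them and is the identity at the base point.

Let $(\sC,b,B)$ be the Hochschild chain complex in its non-unital form, with a unit adjoined to $V$ and the chain consisting of that unit alone omitted \cite{Sher}. Its linear dual is
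\[
\sX=\Omega^1_\natural\oplus R/\C,\qquad
\Omega^1_\natural=\Omega^1R/[R,\Omega^1R]=\bigoplus_i dx_i\cdot R .
\]
A derivation $\varphi$ acts on $\sX$ by the Lie derivative $L_\varphi$. The transpose of $b$ is the sum of $L_m$ and the map $dx_i\cdot w\mapsto\pm[x_i,w]$. The transpose of $B$ is $w\mapsto dw$. We denote the transposes by the same letters.

From now on $C$ stands for either $\g$ or $\sX$, and $D$ for its differential, $\ad m$ or $b$. On $\g$ we put $L_\varphi=\ad\varphi$. In both cases the differential of a deformation $m+\varphi$ is $D+L_\varphi$.

The space $C$ has a topological basis $\mu\otimes w$. Here $w$ is a word, of length $\ell(w)$, and $\mu$ lies in a finite set: $\mu=\partial/\partial x_i$ for $\g$, and $\mu=dx_i$ or $1$ for $\sX$, where $1\otimes1$ is omitted. Let $C_{\ge a}$ be the closed span of the basis vectors with $\ell(w)\ge a$. The differential raises length. For $y=\sum y_{\mu,w}\,\mu\otimes w$ and $0<r\le1$ put
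\[
\|y\|_r=\sum|y_{\mu,w}|\,r^{\ell(w)},\qquad
|y|_r=\sum(1+\ell(w))\,|y_{\mu,w}|\,r^{\ell(w)},
\]
and use the same norms on $R$. They may be infinite, and $y$ is convergent exactly when $\|y\|_r<\infty$ for some $r$. For $0<\sigma\le1$ we have the Cauchy inequality
\begin{equation}\label{cauchy}
|y|_{re^{-\sigma}}\le2\sigma^{-1}\|y\|_r .
\end{equation}
If an operator $E$ raises length, then its operator norms satisfy
\begin{equation}\label{raise}
\|E\|_r\le(r/r_1)\,\|E\|_{r_1}\qquad(r\le r_1).
\end{equation}
By the method of majorants, convergent automorphisms of $R$ form a group which preserves convergent derivations.

We can write $L_\varphi=\hat\varphi+M_\varphi$. Here $\hat\varphi(\mu\otimes w)=\pm\mu\otimes\varphi(w)$. The operator $M_\varphi$ changes $\mu$ and multiplies $w$ on the left and right by the parts of the words in $\varphi(x_i)$ which precede and follow one letter. Therefore
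\begin{equation}\label{basic}
\|\hat\varphi y\|_r\le r^{-1}\|\varphi\|_r\,|y|_r,\qquad
\|M_\varphi y\|_r\le r^{-1}|\varphi|_r\,\|y\|_r .
\end{equation}
Only $\hat\varphi$ is unbounded.

\subsection{A homotopy from smoothness}

The first step is an instance of the ghost lemma; see for example \cite{Rou}. Our $A_\infty$-bimodules are not required to be unital.

\begin{lemma}\label{ghost}
There is $N\ge1$ such that any composite of $N$ morphisms of $A_\infty$-bimodules, each of which is zero as a morphism of left modules, is null-homotopic. The same holds for right modules.
\end{lemma}

\begin{proof}
Let $A^+\cong A\times\C$ be the result of adjoining a unit to $A$. It is smooth. The homotopy category of $A_\infty$-bimodules is the derived category of $A^+$-bimodules \cite{Lef}. By smoothness, the diagonal $A^+$ is a summand of an object with a filtration of some length $N$ whose quotients are finite sums of shifts of $A^+\otimes A^+$. Tensoring over $A^+$, we see that any bimodule $Y$ is a summand of an $N$-step extension of sums of shifts of $Y\otimes A^+$.

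Morphisms from $Y\otimes A^+$ to a bimodule are the same as morphisms of left modules from $Y$. So each of the given morphisms annihilates all maps from shifts of $Y\otimes A^+$. By induction on the number of steps, a composite of $N$ of them annihilates all maps from $Y$. Take for $Y$ the source of the composite, and apply this to its identity map.
\end{proof}

\begin{proposition}\label{khom}
There is a continuous odd operator $k:C_{\ge N}\to C$ such that $Dk+kD$ is the inclusion, and which has the form
\begin{equation}\label{kform}
k(\mu\otimes x_{i_1}\cdots x_{i_N}\,w)=\sum_{\mu',u,v}\pm\,k^{\mu',u,v}_{\mu,i_1\dots i_N}\;\mu'\otimes u\,w\,v .
\end{equation}
Here $u$ and $v$ run over words, and the coefficients do not depend on $w$.
\end{proposition}

\begin{proof}
Consider a free bimodule $P=R\hot E\hot R$, with $E$ finite dimensional, which carries a differential compatible with $m$. Such a $P$ is the dual of the bar construction of a finite dimensional $A_\infty$-bimodule. Continuous bimodule maps are dual to $A_\infty$-premorphisms, and passing to $P/PI$ corresponds to forgetting the action on one side.

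Each $PI^j$ is again a bimodule of this kind, with $E\otimes(V^*)^{\otimes j}$ in place of $E$. The inclusion $PI^{j+1}\to PI^j$ induces the zero map $PI^{j+1}/PI^{j+2}\to PI^j/PI^{j+1}$. By Lemma~\ref{ghost}, the inclusion $PI^N\to P$ is the differential of a continuous bimodule map.

Now pass to $P_\natural=P/[R,P]\cong E\otimes R$. Then $(PI^N)_\natural$ is identified with $E\otimes I^N$, and a bimodule map $PI^N\to P$ induces an operator of the form \eqref{kform}.

If $P$ is the bimodule dual of $\Omega^1R$, then $P_\natural=\g$. If $P$ is the cone of the map $\Omega^1R\to R\hot R$ given by $dx_i\mapsto x_i\otimes1-1\otimes x_i$, then $P_\natural=\Omega^1_\natural\oplus R$. In this case we compose with the projection onto $\sX$.
\end{proof}

\subsection{The commutator estimate}

Nothing is known about the growth of the coefficients of $k$, so we truncate it. Let $h_0$ be the finite sum of the terms of \eqref{kform} with $\ell(u)+\ell(v)\le N$, extended by zero to words of length less than $N$. Clearly $h_0C_{\ge a}\subset C_{\ge a-N}$.

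\begin{lemma}\label{key}
The operator $\Box_0=[D,h_0]$ preserves $C_{\ge N}$, and $\Box_0-1$ raises length on $C_{\ge N}$. There is a constant $c$ such that, for all $0<r\le1$ and all $\varphi\in\g$,
\[
\|h_0\|_r\le c\,r^{-N},\qquad \big\|[L_\varphi,h_0]\big\|_r\le c\,r^{-N-1}|\varphi|_r .
\]
\end{lemma}

\begin{proof}
On $C_{\ge N}$ we have $\Box_0-1=-[D,k-h_0]$, and both $D$ and $k-h_0$ raise length. The bound on $h_0$ is clear. By \eqref{basic} it gives the required bound on $[M_\varphi,h_0]$. It also gives the bound on $[\hat\varphi,h_0]$ for words of length at most $N+1$.

Consider a longer word $zw$, with $\ell(z)=N$. Omitting $\mu$, $\mu'$ and the coefficients, we have
\begin{align*}
h_0\hat\varphi(zw)&=h_0\big(\varphi(z)w\big)\pm\sum u\,\varphi(w)\,v,\\
\hat\varphi h_0(zw)&=\sum\big(\varphi(u)\,w\,v\pm u\,\varphi(w)\,v\pm u\,w\,\varphi(v)\big).
\end{align*}
The terms containing $\varphi(w)$ cancel in the graded commutator. In the remaining terms $\varphi$ is applied to $z$, $u$ or $v$, which have length at most $N$. Their total norm is at most $c\,r^{-N-1}\|\varphi\|_r\,r^{\ell(zw)}$.
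\end{proof}

\section{Newton's method}\label{s3}

In this section we solve the Maurer--Cartan equation, and compare its solutions, in the presence of a commutator estimate. We fix the following data.

\begin{enumerate}
\item A graded Lie algebra $\fL$ of derivations of an algebra $\sR$ of formal series. It is complete for a filtration with $[\fL_{\ge a},\fL_{\ge b}]\subset\fL_{\ge a+b-1}$, and the even elements of $\fL_{\ge2}$ can be exponentiated.
\item An odd operator $h$ on $\fL$ and integers $N\ge0$ and $L\ge2N+2$, with $h\fL_{\ge a}\subset\fL_{\ge a-N}$.
\item Norms $\|\cdot\|_s\le|\cdot|_s$ on $\fL$ and $\sR$, for $0\le s\le1$, with values in $[0,\infty]$. They decrease with $s$, are countably subadditive on formally convergent series, and satisfy $|y|_{s+\sigma}\le2\sigma^{-1}\|y\|_s$.
\item A constant $M\ge1$ such that, for all $y,z\in\fL$, $w\in\sR$ and all $s$,
\begin{equation}\label{axioms}
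\begin{aligned}
\|hy\|_s&\le M\|y\|_s,&\qquad \|[y,z]\|_s&\le M|y|_s|z|_s,\\
\|[\ad y,h]z\|_s&\le M|y|_s\|z\|_s,& \|y(w)\|_s&\le M|y|_s|w|_s .
\end{aligned}
\end{equation}
\end{enumerate}

For odd $\theta\in\fL$ put $F_\theta=\frac12[\theta,\theta]$ and $\Box_\theta=[\ad\theta,h]$.

\begin{definition}
The element $\theta$ is \emph{regular} if, for every $a\ge L$, the operator $\ad\theta$ preserves $\fL_{\ge a}$ and $\Box_\theta$ is an automorphism of $\fL_{\ge a}$. It is \emph{$M$-regular} if moreover $\|\Box_\theta^{-1}\|_s\le M$ on $\fL_{\ge L}$ for all $s$.
\end{definition}

Let $\theta$ be regular and let $\psi\in\fL_{\ge L-N}$ be odd. Then $[\ad\psi,h]$ raises the filtration by at least $L-2N-1\ge1$, so $\theta+\psi$ is regular. If $\theta$ is $M$-regular and $|\psi|_{s}\le1/(2M^2)$, the Neumann series gives
\begin{equation}\label{neumann}
\|\Box_{\theta+\psi}^{-1}\|_{s'}\le2M\qquad(s'\ge s).
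\end{equation}
In both proofs below, $s_n=1-2^{-n}$ and $\sigma_n=s_{n+1}-s_n=2^{-n-1}$.

\subsection{Existence}

\begin{proposition}\label{exist}
Let $\theta$ be regular, with $F_\theta\in\fL_{\ge L}$. The iteration
\[
\theta_0=\theta,\qquad\theta_{n+1}=\theta_n-h\,\Box_{\theta_n}^{-1}F_{\theta_n}
\]
converges formally to an element $\theta+\psi$ of square zero, with $\psi\in\fL_{\ge L-N}$. If $\theta$ is $M$-regular and $\epsilon=\|F_\theta\|_0\le2^{-13}M^{-5}$, then $|\psi|_1\le11M^2\epsilon$.
\end{proposition}

\begin{proof}
Write $D=\ad\theta_n$, $\Box=\Box_{\theta_n}$ and $F=F_{\theta_n}$. Put $y=\Box^{-1}F$ and $\psi_n=-hy$. We have $DF=0$ and $D^2=\ad F$, so that $D\Box-\Box D=[\ad F,h]$. Therefore $\Box Dy=-[\ad F,h]y$, and
\begin{equation}\label{step}
F_{\theta_{n+1}}=F-Dhy+\tfrac12[\psi_n,\psi_n]
=-h\,\Box^{-1}[\ad F,h]\,y+\tfrac12[\psi_n,\psi_n].
\end{equation}
If $F\in\fL_{\ge a}$ with $a\ge L$, then $\psi_n\in\fL_{\ge a-N}$, and \eqref{step} lies in $\fL_{\ge2a-2N-1}\subset\fL_{\ge a+1}$. This proves the formal statement.

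Put $\epsilon_n=\|F_{\theta_n}\|_{s_n}$. As long as \eqref{neumann} holds for $\theta_n$ and $s'\ge s_n$, we obtain from \eqref{axioms} and \eqref{step} that
\[
|\psi_n|_{s_{n+1}}\le4M^2\sigma_n^{-1}\epsilon_n,\qquad
\epsilon_{n+1}\le16M^5\sigma_n^{-2}\epsilon_n^2 .
\]
By induction $\epsilon_n\le8^{-n}\epsilon$ and $\sum_{j\le n}|\psi_j|_{s_{n+1}}\le11M^2\epsilon\le1/(2M^2)$. The last inequality gives \eqref{neumann} at the next step.
\end{proof}

\subsection{Equivalence}

\begin{proposition}\label{rigid}
Let $\theta$ and $\theta'$ be odd elements of square zero, with $\theta$ regular and $\theta'-\theta\in\fL_{\ge L}$. Then $G\theta'=\theta G$ for an automorphism $G$ of $\sR$ which is an infinite product of exponentials of elements of $\fL_{\ge L-N}$. If $\theta$ is $M$-regular and $\|\theta'-\theta\|_0\le2^{-13}M^{-5}$, then $\|Gw\|_1\le2\|w\|_0$ for all $w\in\sR$.
\end{proposition}

\begin{proof}
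Put $\delta=\theta'-\theta$ and $\xi=h\Box_\theta^{-1}\delta$. We have $[\theta,\delta]=-\frac12[\delta,\delta]$, and $\Box_\theta$ commutes with $\ad\theta$. Hence
\[
[\xi,\theta']=q-\delta,\qquad q=[\xi,\delta]-\tfrac12h\,\Box_\theta^{-1}[\delta,\delta].
\]
It follows that $e^{\xi}\theta'e^{-\xi}=\theta+\delta'$, where
\[
\delta'=q+\sum_{j\ge1}\frac{(\ad\xi)^j(q-\delta)}{(j+1)!}.
\]
If $\delta\in\fL_{\ge a}$, then $\delta'\in\fL_{\ge2a-N-1}\subset\fL_{\ge a+1}$. Repeating the step gives $G=\cdots e^{\xi_1}e^{\xi_0}$.

For the estimate, let $\epsilon=\|\delta\|_s$ and $\eta=16M^3\sigma^{-2}\epsilon$. Then $\|q\|_{s+\sigma/2}\le\frac32\eta\epsilon$ and $|\xi|_{s+\sigma/2}\le4M^2\sigma^{-1}\epsilon$. Divide the interval $[s+\sigma/2,s+\sigma]$ into $j$ equal parts. This gives
\[
\|(\ad\xi)^jz\|_{s+\sigma}\le(j\eta)^j\|z\|_{s+\sigma/2},
\]
and the same bound for $\xi^j$ acting on $\sR$. So if $e\eta\le\frac12$, then
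\[
\|\delta'\|_{s+\sigma}\le13\eta\epsilon,\qquad
\|e^\xi w-w\|_{s+\sigma}\le2e\eta\,\|w\|_s .
\]
Apply this with $s=s_n$ and $\sigma=\sigma_n$. By induction $\epsilon_n\le8^{-n}\epsilon_0$ and $\eta_n\le2^{-7-n}$. Summing the increments of $Gw$ gives the last assertion.
\end{proof}

\section{The analytic moduli space}\label{s4}

We apply Sect.~\ref{s3} first with the filtration by length, to make $m$ converge, and then with the filtration by order in the parameters.

\subsection{A convergent model}

Take $\fL=\g$, $\sR=R$, $h=h_0$ and $L=5N+6$, with the norms of radius $re^{-s}$. By \eqref{basic} and Lemma~\ref{key}, the inequalities \eqref{axioms} hold with $M=c\,r^{-N-1}$. By Lemma~\ref{key} the element $m$ is regular, and this remains true if $L$ is lowered to $L-N$.

Let $\theta$ be the polynomial derivation obtained from $m$ by discarding the words of length at least $L$. Then $F_\theta$ is a polynomial in $\g_{\ge L}$, so $\|F_\theta\|_r=O(r^L)$. On $\g_{\ge N}$ the operator $\Box_\theta-1$ raises length, and it is bounded at radius $1$. By \eqref{raise}, $\theta$ is $M$-regular for small $r$.

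Since $L>5(N+1)$, Proposition~\ref{exist} applies for small $r$. It gives a convergent $m'$ of square zero with $m'-m\in\g_{\ge L-N}$. By the formal part of Proposition~\ref{rigid}, $m'$ is isomorphic to $m$. So $A$ has a convergent minimal model.

Suppose next that $m$ and $m'$ are two convergent minimal models. They are formally isomorphic. After conjugating $m'$ by a polynomial truncation of a formal isomorphism, we may assume that $m'-m\in\g_{\ge L}$. Then $\|m'-m\|_r=O(r^L)$, and $m$ is $M$-regular for small $r$ as before. Proposition~\ref{rigid} gives a convergent isomorphism.

\emph{From now on $m$ is convergent.}

\subsection{Harmonic representatives}

\begin{proposition}\label{hodge}
Let $C$ be $\g$ or $\sX$. There are $r_0>0$, a projection $\pi$ of $C$ onto a finite dimensional space $H_C$ of cocycles with finite norm at $r_0$, and an odd operator $h$, with the following properties.
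\begin{enumerate}
\item $\pi D=\pi h=h\pi=0$, and $U=[D,h]+\pi$ is invertible.
\item For $r$ in any compact subinterval of $(0,r_0]$, the operators $h$, $\pi$ and $U^{\pm1}$ are uniformly bounded, and
\[
\|[L_\varphi,h]\|_r+\|\pi L_\varphi\|_r\le c\,|\varphi|_r\qquad(\varphi\in\g).
\]
\end{enumerate}
Consequently $H_C$ represents the cohomology of $C$. It also represents the cohomology of the subcomplex $C^\circ$ of elements with finite norm for all $r<r_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{key}, $\Box_0$ is bounded at small radii. By \eqref{raise} there is $r_1$ such that $\|\Box_0-1\|_r\le\frac12$ on $C_{\ge N}$ for $r\le r_1$. So $\Box_0$ is invertible on $C_{\ge N}$, both formally and in these norms.

Split the finite dimensional space $C/C_{\ge N}$ into a part $\bar C'$ killed by some power $\Box_0^e$ and a part $\bar C''$ on which $\Box_0$ is invertible. Let $C''\subset C$ be the preimage of $\bar C''$. Then $\Box_0$ is invertible on $C''$, with inverse bounded locally uniformly in $r\le r_1$.

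A vector in $\bar C'$ has a unique lift to $C'=\ker\Box_0^e$. Indeed, if $y$ is a polynomial lift, we subtract from it the solution $z\in C_{\ge N}$ of $\Box_0^ez=\Box_0^ey$. So $C'$ is finite dimensional, its elements have finite norm at $r_1$, and $C=C'\oplus C''$. Both summands are preserved by $D$, because they are the kernel and the image of $\Box_0^e$. The projection $P$ onto $C'$ vanishes on $C_{\ge N}$.

Split the complex $C'$ into a space $H_C$ of cocycles and an acyclic part, and let $h_1$ be a contraction of the acyclic part. Let $\pi$ be the resulting projection of $C$ onto $H_C$, and put
\[
h=(1-P)\,h_0\,(1-P)+h_1P .
\]
Then $U=\Box_0(1-P)+P$, and the first property follows.

Fix $r_0<r_1$. The operators $h-h_0$ and $\pi$ vanish on $C_{\ge2N}$, and their values have finite norm $|\cdot|_{r_0}$. If $g$ is any such operator, then $gL_\varphi$ vanishes on $C_{\ge2N+1}$. So \eqref{basic} bounds both $gL_\varphi$ and $L_\varphi g$ by $c|\varphi|_r$. Together with Lemma~\ref{key}, this gives the second property.

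Finally, on $\ker\pi$ the null-homotopic chain map $[D,h]$ is invertible, in $C$ and in $C^\circ$. So $\ker\pi$ is acyclic in both.
\end{proof}

\subsection{The universal deformation}\label{univ}

Take the $e_a$ to be a basis of $H_\g$. Let $\sO=\C[[t]]$, with maximal ideal $\fm$, and let $\sR=\sO\hot R$. Let
\[
\fL=\Der\sO\oplus(\sO\hot\g)
\]
be the Lie algebra of derivations of $\sR$ which preserve $\sO$. We filter it by $\fL_{\ge a}=\fm^a\fL$, and take $N=0$ and $L=2$ in Sect.~\ref{s3}. The equations in Theorem~\ref{thmA} say exactly that $Q+m+\varphi$ has square zero in $\fL$. The purpose of including $\Der\sO$ is to make the linearized problem acyclic.

Fix $r\le r_0$, and let $\rho\le1$. A monomial of $\fL$ of degree $j$ in $t$ and of length $\ell$ in $x$ is given the weight
\[
r^{\ell}\rho^{\,j-1}e^{-s(\ell+j)},\qquad0\le s\le2 .
\]
A monomial of $\sR$ is given $\rho$ times this weight. These weights define $\|\cdot\|_s$, and an extra factor $1+\ell+j$ defines $|\cdot|_s$.

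Put $\theta_0=m+t^ae_a$. For a vector field $\nu$ we have $[t^ae_a,\nu]=\pm\nu^ae_a$. So for $\psi\in\sO\hot\g$ there is a unique vector field $\varpi(\psi)$ with $[t^ae_a,\varpi(\psi)]=\pi\psi$. Define an $\sO$-linear operator on $\fL$ by
\[
\tilde h(\nu+\psi)=\varpi(\psi)+h\psi .
\]

\begin{lemma}\label{setup}
There is $M$, independent of $\rho$, such that \eqref{axioms} holds for $\tilde h$, and $\theta_0$ is $M$-regular for small $\rho$. Moreover $F_{\theta_0}\in\fL_{\ge2}$ and $\|F_{\theta_0}\|_0=O(\rho)$.
\end{lemma}

\begin{proof}
With our weights, the action of a vector field on the coefficients contributes no power of $\rho$. The bracket of $\g$ contributes a factor $\rho\le1$. This proves \eqref{axioms}, except for the commutator estimate.

For that estimate let $y=\kappa+\phi$, with $\kappa\in\Der\sO$. Then $\ad y$ is a sum of three operators. The first is the action of $\kappa$ on all coefficients in $\sO$, and it commutes with $\tilde h$. The second is $L_\phi$ on $\sO\hot\g$, and its commutator with $\tilde h$ is bounded by Proposition~\ref{hodge}. The third sends a vector field $\nu$ to $\pm\nu(y)$, and has norm at most $c|y|_s$.

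Write $\ad\theta_0=D_0+D_1$, where
\[
D_0(\nu+\psi)=[t^ae_a,\nu]+D\psi,\qquad D_1(\nu+\psi)=[t^ae_a,\psi].
\]
Using $\pi D=h\pi=0$, we find that $[D_0,\tilde h]$ is the identity on $\Der\sO$ and is $U$ on $\sO\hot\g$. The operator $[D_1,\tilde h]$ raises the filtration and has norm $O(\rho)$. Hence $\Box_{\theta_0}$ is an automorphism of every $\fL_{\ge a}$, $a\ge0$, with uniformly bounded inverse. Finally, $F_{\theta_0}=\frac12[t^ae_a,t^be_b]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
It remains to construct $Q$ and $\varphi$. For small $\rho$, Proposition~\ref{exist} gives an element $\theta=Q+m+\varphi$ of square zero with
\begin{equation}\label{small}
\theta-\theta_0\in\fL_{\ge2},\qquad|\theta-\theta_0|_1=O(\rho).
\end{equation}
In particular $Q$ and $\varphi$ converge.
\end{proof}

The iteration is defined formally, so $\theta$ does not depend on $r$ or $\rho$. The estimate \eqref{small} holds for every $r\le r_0$, as $\rho\to0$.

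\subsection{Completeness}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Embed $S$ in a germ of affine space. Give the completed local ring $\widehat\sO_S$ the quotient of the $\ell^1$-norm of a small polydisc. This norm is countably subadditive, and elements of finite norm are convergent.

Replace $\fL$ and $\sR$ by their completed tensor products with $\widehat\sO_S$. We count the maximal ideal $\fm_S$ as having order two in the filtration. Lemma~\ref{setup} remains true. Choose $r$ within the radius of convergence of $\chi$. For each $\rho$ choose the polydisc so small that $|\chi|_0\le\rho$.

Put $\theta_0'=\theta_0+\chi$. Since $m+\chi$ has square zero,
\[
F_{\theta_0'}=[\chi,t^ae_a]+F_{\theta_0}.
\]
This lies in $\fL_{\ge2}$, has norm $O(\rho)$, and vanishes at $t=0$. By \eqref{neumann}, $\theta_0'$ is $2M$-regular for small $\rho$. Proposition~\ref{exist} gives an element $\theta'$ of square zero with $|\theta'-\theta_0'|_1=O(\rho)$.

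The elements of $\fL$ which vanish at $t=0$ form a subalgebra, preserved by $\tilde h$ and by $\ad\theta_0'$. The corrections in the iteration therefore lie in this subalgebra. So if $q:\sR\to\widehat\sO_S\hot R$ sets $t=0$, we have
\[
q\,\theta'=(m+\chi)\,q .
\]

By \eqref{small}, $\theta-\theta'$ lies in $\fL_{\ge2}$ and has norm $O(\rho)$ at $s=1$. On the range $1\le s\le2$ the element $\theta'$ is $4M$-regular. Proposition~\ref{rigid}, applied on this range, gives a convergent automorphism $G$ with $G\theta=\theta'G$. It preserves $\widehat\sO_S\hot\sO$, and it is the identity modulo $t$ and $\fm_S$. Thus
\[
qG\,\theta=(m+\chi)\,qG .
\]

The functions $f^a=qG(t^a)$ are holomorphic on $S$ and vanish at the base point. Those of nonzero degree are zero. Applying the last equation to $t^a$ shows that $f^*(Q^a)=0$. So $f$ maps $S$ to $K$. The series $qG(x_i)$ define a convergent equivalence between $f^*\varphi$ and $\chi$. Its first order part identifies $df$ with the Kodaira--Spencer map. For a formal deformation the same argument applies with the norms omitted.
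\end{proof}

\section{The Gauss--Manin connection}\label{s5}

In this section $A$ is anomaly-free. We let $t$ denote the coordinates on an arbitrary smooth graded germ, and keep the notation $\sO=\C[[t]]$ and $\fm$. For $1\le n\le\infty$ put $\sO_n=\sO/\fm^n$, with $\sO_\infty=\sO$.

\subsection{The formal theory}

Let $\varphi$ be a deformation over $\sO_n$, and let $b_\varphi=b+L_\varphi$. Getzler \cite{Get} attaches to a cochain $\psi$ an operator $\mathrm I(\psi)=\mathrm I_0(\psi)+\hbar\,\mathrm I_1(\psi)$ on $\sC\hot\sO_n[[\hbar]]$; see \cite{Sher} for the non-unital complex. We use the following facts, with signs normalized accordingly. They are identities between insertion operators, and hold in the presence of curvature.

\begin{enumerate}
\item[(G1)] $\mathrm I_0$ is a chain-level action of Hochschild cochains on Hochschild chains, and it induces the cap product.
\item[(G2)] For a derivation $\nu$ of $\sO_n$, the operator $\hbar\nabla_\nu=\hbar\nu+\mathrm I(\nu\varphi)$ commutes with $b_\varphi+\hbar B$. For $n=\infty$ the induced connection on homology is flat.
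\item[(G3)] Each of $\mathrm I_0(\psi)$ and $\mathrm I_1(\psi)$ is a signed sum over the ways of inserting $\psi$ into a cyclic word, together with at most one copy of $m+\varphi$ or the adjoined unit.
\end{enumerate}

The next lemma is standard. We include the proof because it is needed for finite $n$ as well.

\begin{lemma}\label{free}
The complex $(\sC\hot\sO_n[[\hbar]],\,b_\varphi+\hbar B)$ is homotopy equivalent to the module $\HH_\bullet(A)\otimes\sO_n[[\hbar]]$ with zero differential.
\end{lemma}

\begin{proof}
The perturbation lemma gives a homotopy equivalence with this module, carrying some differential $\bd$. Since $A$ is anomaly-free, $\bd$ vanishes at $t=0$. Let $E=t^a\partial_a$. Transferring $\hbar\nabla_E$ gives an operator $\hbar E+\Gamma$ which commutes with $\bd$, where $\Gamma$ is linear and vanishes at $t=0$. Thus $\hbar E(\bd)+[\Gamma,\bd]=0$. If $\bd_j$ is the term of lowest order in $t$, we obtain $\hbar j\,\bd_j=0$ with $j\ge1$. So $\bd=0$.
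\end{proof}

For $n=\infty$ denote the homology by $\sH$. It is free over $\sO[[\hbar]]$, and its dual is the cohomology of $(\sX[[t,\hbar]],\,b_\varphi+\hbar B)$.

\subsection{Gevrey estimates}

Now let $\varphi$ be convergent. We call a series $\sum c_n(t)\hbar^n$ \emph{Gevrey} if $\|c_n\|\le c^{n+1}n!$, in the $\ell^1$-norm of some fixed radius $\rho$ in $t$. For series with values in $\sX$ we also fix a radius $r$. Gevrey matrices form an algebra, and a Gevrey matrix which is invertible at $t=\hbar=0$ has a Gevrey inverse.

\begin{definition}\label{gevdef}
A splitting is \emph{Gevrey} if the dual basis of $H^\bullet(\sX[[\hbar]],\,b+\hbar B)$ is represented by Gevrey cocycles.
\end{definition}

\begin{proposition}\label{gevrey}
The module $\sH$ has a basis in which $\hbar\nabla_a=\hbar\partial_a+\Gamma_a(t,\hbar)$ with $\Gamma_a$ Gevrey. A splitting is Gevrey if and only if it is related to this basis at $t=0$ by a Gevrey matrix.
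\end{proposition}

\begin{proof}
By duality we may work with $\sX$. Take $h$, $\pi$ and $H_\sX$ from Proposition~\ref{hodge}. Decrease $r_0$ so that $\varphi$, and any given Gevrey cocycles, converge beyond this radius. All bounds below are uniform for $r_0/e\le r\le r_0$. The inclusion $\sX^\circ[[t,\hbar]]\subset\sX[[t,\hbar]]$ is a quasi-isomorphism, because it is one modulo $(t,\hbar)$.

The perturbation $L_\varphi$ is unbounded, so we treat it by spectral projection. Put $\Box=[b,h]$ and
\[
\Box_t=[b_\varphi,h]=\Box+[L_\varphi,h].
\]
By Proposition~\ref{hodge} this is a bounded operator, and $\Box_t-\Box$ has norm $O(\rho)$. On a small circle around $z=0$ the resolvent
\[
(z-\Box)^{-1}=z^{-1}\pi+(z-U)^{-1}(1-\pi)
\]
is uniformly bounded. So for small $\rho$ we can form the Riesz projection
\[
P_t=\frac1{2\pi\sqrt{-1}}\oint(z-\Box_t)^{-1}dz=\pi+O(\rho).
\]
It commutes with $b_\varphi$, since $\Box_t$ does. Define
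\[
i=P_t|_{H_\sX},\qquad p=(\pi P_t\pi)^{-1}\pi P_t,\qquad
h_t=(1-P_t)\,h\,(\Box_t+P_t)^{-1}(1-P_t),
\]
where $\pi P_t\pi$ is inverted on $H_\sX[[t]]$. These operators are bounded and satisfy
\[
pi=1,\qquad ip=P_t,\qquad[b_\varphi,h_t]=1-ip .
\]

Next apply the perturbation lemma to $\hbar B$, in the form which needs no side conditions \cite{Cra}. It gives a differential $\bd$ on $H_\sX[[t,\hbar]]$ and quasi-isomorphisms
\[
\bi=\sum_{n\ge0}(-\hbar)^n(h_tB)^n\,i,\qquad
\bp=\sum_{n\ge0}(-\hbar)^n\,p\,(Bh_t)^n .
\]
Compose $\bi$ with the dual of the equivalence in Lemma~\ref{free}. We get a chain map to a free module with zero differential, and it is an isomorphism modulo $(t,\hbar)$. It is therefore an isomorphism, and $\bd=0$. So $\bi$ provides a basis of the cohomology.

We have $\|By\|_r\le c|y|_r$. Apply \eqref{cauchy} $n$ times with step $\sigma/n$. This shows that $(h_tB)^n$ and $(Bh_t)^n$, as operators from radius $r$ to radius $re^{-\sigma}$, have norm at most
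\[
(cn/\sigma)^n\le(ce/\sigma)^n\,n! .
\]
Hence $\bi$ and $\bp$ preserve Gevrey series, with an arbitrarily small loss of radius. By (G3), the transposes of $\mathrm I_0(\partial_a\varphi)$ and $\mathrm I_1(\partial_a\varphi)$ involve at most two choices of a letter. So they are also bounded after a small loss of radius, and the same is true of $\partial_a$.

The connection matrix is $(\bp\bi)^{-1}\bp\,\hbar\nabla_a\bi$, applied to the constant vectors, and $\bp\bi=1+O(\hbar)$. It is therefore Gevrey. The last assertion follows by applying $\bi$ and $(\bp\bi)^{-1}\bp$ at $t=0$.
\end{proof}

In particular Gevrey splittings exist. In the $\Z$-graded case $\hbar$ has nonzero degree and $\HH_\bullet(A)$ is finite dimensional. So two homogeneous bases differ by a matrix which is polynomial in $\hbar$, and every homogeneous splitting is Gevrey.

\subsection{The normal form}

\begin{proof}[Proof of Theorem~\ref{thmC}]
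Work in the basis of Proposition~\ref{gevrey}. Let $g_0(\hbar)$ be the Gevrey matrix of the splitting.

We first recall the formal construction \cite{Bar}. By flatness there is a fundamental solution $\Phi$ of $\nabla\Phi=0$, with entries in $\C((\hbar))[[t]]$ and with $\Phi(0)=g_0$. Order by order in $t$ it factors as $\Phi=gS$, where $g$ has no negative powers of $\hbar$ and $S-1$ has only negative powers. In the frame $g$ the connection matrix is $-dS\,S^{-1}$, which has only negative powers of $\hbar$. It also has at most a simple pole. So it has the form \eqref{normal}.

Put $\Gamma=t^a\Gamma_a$ and $C=t^aC_a$. Then $\hbar Eg=gC-\Gamma g$. Let a bar denote the value at $\hbar=0$, and put $\mathsf S y=(y-\bar y)/\hbar$. The equation is equivalent to
\begin{equation}\label{radial}
C=\bar g^{-1}\bar\Gamma\bar g,\qquad
Eg=\mathsf S\big(g\,\bar g^{-1}\bar\Gamma\bar g-\Gamma g\big).
\end{equation}
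Since $\Gamma$ vanishes at $t=0$, this determines $g$ recursively from $g_0$.

Let $\sG_\lambda$ be the Banach algebra of matrix series $\sum c_n(t)\hbar^n$ with norm $\sum\|c_n\|\lambda^n/n!$, for a fixed small radius in $t$. For $\lambda'<\lambda$ we have $n\lambda'^{\,n-1}\le\lambda^n/(\lambda-\lambda')$, and hence
\[
\|\mathsf Sy\|_{\lambda'}\le(\lambda-\lambda')^{-1}\|y\|_\lambda .
\]
The function $\Gamma_z=z^{-1}\Gamma(zt,\hbar)$ is holomorphic for $|z|<1$, with values in some $\sG_{\lambda_0}$ which contains $g_0$. In terms of $G(z)=g(zt,\hbar)$, equation \eqref{radial} reads
\[
\frac{dG}{dz}=\mathsf S\big(G\,\bar G^{-1}\bar\Gamma_z\bar G-\Gamma_zG\big),\qquad G(0)=g_0 .
\]

On a fixed ball around $g_0$ in $\sG_\lambda$, for $\lambda\le\lambda_0$, the right side is holomorphic with values in $\sG_{\lambda'}$. Its norm and its Lipschitz constant are at most $c/(\lambda-\lambda')$. These are the hypotheses of the abstract Cauchy--Kovalevskaya theorem \cite{Nir,Nis}. It gives a solution which is holomorphic near $z=0$, with values in $\sG_{\lambda_0/2}$.

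By uniqueness of the recursion, the Taylor series of this solution is $g(zt,\hbar)$. So $g$ is Gevrey on a smaller polydisc, and $C_a=\bar g^{-1}\bar\Gamma_a\bar g$ is holomorphic.
\end{proof}

\section{Applications}\label{s6}

We return to the universal element $\theta=Q+m+\varphi$ of Sect.~\ref{univ}.

\subsection{The algebra of quantum correlations}

Let $A$ be Calabi--Yau and anomaly-free. The following is the noncommutative Bogomolov--Tian--Todorov theorem \cite{KKP,Iwa}. We give a proof which covers both gradings.

\begin{lemma}\label{btt}
$Q=0$.
\end{lemma}

\begin{proof}
Suppose that $Q\in\fm^n\Der\sO$, with $n\ge2$. Then $\varphi$ is a deformation over $\sO_n$. By Lemma~\ref{free}, its Hochschild homology is free over $\sO_n$, and $\Omega$ lifts to a cycle. By (G1), cap product with this cycle is a chain map $\g\otimes\sO_n\to\sC\otimes\sO_n$. It is a quasi-isomorphism, since it is one modulo $\fm$. So the cohomology of $\g\otimes\sO_n$ has dimension $\dim H\cdot\dim\sO_n$.

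The complex $(\fL/\fL_{\ge n},\ad\theta)$ is acyclic, because $\Box_\theta$ is a null-homotopic automorphism of it. It contains $\g\otimes\sO_n$ as a subcomplex, with quotient $\Der\sO/\fm^n\Der\sO$. This quotient has dimension $\dim H\cdot\dim\sO_n$, and we have just seen that its cohomology has the same dimension. So its differential vanishes. This means that $[Q,\partial_a]\in\fm^n\Der\sO$ for all $a$, and hence $Q\in\fm^{n+1}\Der\sO$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
By Lemma~\ref{btt}, $\varphi$ is a convergent deformation over the whole graded germ with coordinates $t^a$. By Theorem~\ref{thmC} the matrices $C_a$ are holomorphic. Flatness of \eqref{normal} says that they commute, and that the form $dt^aC_a$ is closed.

So the first equation in \eqref{qcoord} defines holomorphic functions $\tau^a$ which vanish at the origin. By (G1) we have $C_a(0)\Omega=e_a\cap\Omega$. Hence $\tau^a=t^a+O(t^2)$, and the $\tau^a$ are coordinates. The functions $A_{ab}{}^c$ are holomorphic, being the entries of the connection matrices in these coordinates.

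In the coordinates $\tau$ we have $C_a\Omega=e_a\cap\Omega$ identically. So the product $\partial_a*\partial_b=A_{ab}{}^c\partial_c$ corresponds to $C_aC_b\Omega$. It is commutative and associative because the $C_a$ commute. The constant vector field which corresponds to $\Omega$ is a unit. Closedness gives the symmetry of $\partial_aA_{bc}{}^d$ in its lower indices.

These are the relations of an on-shell quantum correlation algebra \cite{Park}, for the products
\[
\grave m_n(\partial_{a_1},\dots,\partial_{a_n})=\partial_{a_1}\cdots\partial_{a_{n-2}}A_{a_{n-1}a_n}{}^c(0)\,\partial_c .
\]
The bound on $\grave m_n$ is the Cauchy estimate. The last assertion follows from Kaledin's theorem and the remark after Proposition~\ref{gevrey}.
\end{proof}

\subsection{The WDVV equation and correlation functions}

If the splitting is compatible with the higher residue pairing, the formal structure is a Frobenius manifold \cite{Bar,KKP,GPS}. Its metric is constant in the coordinates $\tau$, and the third derivatives of its potential are the $A_{ab}{}^c$ with one index lowered. By Theorem~\ref{thmD} the potential is a convergent solution of the WDVV equation.

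In \cite{Park} all correlation functions are recovered from the series $T^c$ defined by
\[
\hbar\,\partial_a\partial_bT^c+A_{ab}{}^e\,\partial_eT^c=0,\qquad T^c=\tau^c+O(\tau^2).
\]
Their generating function is $Z=1-\hbar^{-1}T^c\iota_c$, where $\iota_c\in\C[[\hbar]]$ are the on-shell expectation values.

\begin{corollary}
In the situation of Theorem~\ref{thmD}, the $T^c$ are holomorphic in $\tau$ near $0$ and entire in $1/\hbar$. If the $\iota_c$ are Gevrey, then all the Laurent coefficients of $Z$ in $\hbar$ converge on one polydisc.
\end{corollary}

\begin{proof}
The coefficient of $\hbar^{-k}$ in $\partial_bT^c$ is a $k$-fold iterated integral of the $A_{ab}{}^c$. Its norm at radius $\rho$ is at most $c\,(c\rho)^k/k!$. This proves the first statement. In the product with $\iota_c$ it is multiplied by a coefficient of size at most $c^{k+j+1}(k+j)!$. Since $(k+j)!/k!\le2^{k+|j|}|j|!$, the sum over $k$ converges for all small $\rho$, with a bound on $\rho$ which does not depend on $j$.
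\end{proof}

\subsection{Periods and quantization}

\begin{corollary}
Let $A$ be $\Z$-graded and Calabi--Yau. Then $K$ is a germ of complex manifold with tangent space $\HH^2(A)$. The period map of the Hodge filtration on periodic cyclic homology is a holomorphic immersion of $K$, and it satisfies Griffiths transversality.
\end{corollary}

\begin{proof}
The germ $K$ is smooth by Lemma~\ref{btt}. Restrict \eqref{normal} to $K$, for a homogeneous splitting, and put $\hbar=1$. We get a holomorphic flat connection. In this frame the Hodge filtration is constant, and the $C_a$ shift it by one step. The differential of the period map is $v\mapsto C_v$. It is injective because $C_v(0)\Omega=v\cap\Omega$.
\end{proof}

The last application needs no Calabi--Yau hypothesis.

\begin{corollary}
Let $A$ be smooth and proper. For every formal deformation over $\C[[z]]$ and every $n$, there is a convergent deformation which is equivalent to it modulo $z^n$.
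\end{corollary}

\begin{proof}
By Theorem~\ref{thmB} the deformation is induced from a formal arc in $K$. The equations of $K$ converge. So by Artin's approximation theorem \cite{Art} there is a holomorphic arc in $K$ which agrees with the formal one modulo $z^n$.
\end{proof}

For example, let $Y$ be a complex projective manifold with a holomorphic Poisson structure, and let $A$ be the endomorphism algebra of a generator of its derived category. Kontsevich's formality theorem \cite{Kon,Yek} gives a formal deformation of $A$, through the identification of the Hochschild complexes of $Y$ and of $A$ \cite{LV}. Hence $Y$ has a holomorphic family of quantizations, as convergent curved $A_\infty$-algebras, which agrees with Kontsevich's formal one to any prescribed order. No vanishing of $H^2(Y,\mathcal O_Y)$ is needed.

\end{document}
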